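\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{\Theta}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\op}{\operatorname}

\title{Gluing cascades of any height in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
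We prove a correspondence theorem between cascades of holomorphic curves for a Morse-Bott contact form and holomorphic curves for a small perturbation of that form. Yao proved such a theorem in dimension three, for rigid and transverse cascades of height one. We allow any dimension, any Morse-Bott families, any compatible almost complex structure, any index, and flow times that are zero or infinite. We assume no transversality. The perturbed curves near a cascade are the zeros of finite dimensional obstruction sections, and these sections converge smoothly to the obstruction section of the cascade itself. In particular transverse cascades of every height can be glued, and so can isolated non-transverse cascades of nonzero local degree.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a closed contact manifold $(Y^{2n-1},\lambda)$ whose closed Reeb orbits occur in Morse-Bott families, and a compatible almost complex structure $J$ on the symplectization $M=\R\times Y$. The symmetry behind such families often makes the $J$-holomorphic curves easy to list. Floer theories, however, are normally defined for nondegenerate forms, so one perturbs
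\[
\lambda\longrightarrow\lambda_\dt=e^{\dt f}\lambda,\qquad J\longrightarrow J_\dt .
\]
As $\dt\to0$, the $J_\dt$-holomorphic curves degenerate into \emph{cascades} \cite{Bou,SFT}. These are collections of $J$-holomorphic curves whose ends are joined by gradient flow lines in the families of orbits. The flow times lie in $[0,\infty]$, and a cascade has \emph{height one} if they are all finite. To compute with cascades one has to reverse this degeneration.

Yao \cite[Theorems 1.1 and 3.5]{Yao} showed that a cascade is the limit of a unique family of $J_\dt$-holomorphic curves under the following hypotheses. The dimension is three, the families are tori, and $J$ and $f$ have a normal form along them. The flow times are positive and finite. The nontrivial components are somewhere injective, and the cascade is rigid and transversely cut out. We remove all of these hypotheses. Stated informally, our result is the following.

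\begin{theorem}\label{thm:intro}
Let $\bu$ be a cascade with smooth components, in any dimension and with any flow times in $[0,\infty]$. Let $K$ and $\cO$ be the kernel and cokernel of its linearized operator. For small $\dt>0$ and each admissible gluing parameter $g$, there is a smooth map $\fs_{\dt,g}$ from a fixed ball in $K$ to $\cO$ whose zeros give $J_\dt$-holomorphic curves. Every sequence of curves converging to $\bu$ is eventually obtained in this way. As the parameters degenerate, $\fs_{\dt,g}$ converges in $C^\infty$ to a map $\fs_0$ whose zeros are the cascades near $\bu$ of the same type.
\end{theorem}

The precise statement is Theorem \ref{thm:main}. A gluing parameter is needed only when some flow time is $0$ or $\infty$. When there is none and $K=\cO=0$, we obtain Yao's theorem in every dimension, and the glued curve is Fredholm regular for \emph{every} small $\dt$. Corollary \ref{cor:main} records the consequences for higher index, higher height and non-transverse cascades.

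\begin{remark}
The theorem is local, as is that of \cite{Yao}. We do not treat components with interior nodes, orientations, or compactness. Our charts contain unbroken $J_\dt$-holomorphic curves only. We also do not resolve the transversality problem for embedded contact homology in higher genus that is described in \cite{Yao2}.
\end{remark}

\subsection{Relations to other work}

Cascades are due to Bourgeois \cite{Bou} and Frauenfelder \cite{Fra}. Bourgeois' thesis introduced the degeneration studied here, in all dimensions, together with a gluing scheme. Bourgeois and Oancea \cite{BO} developed that scheme in detail for Floer cylinders and circles of Hamiltonian orbits. In that setting they prove a bijection in the rigid case, and they show that broken cascades also occur as limits. Oh and Zhu glue two Floer solutions to a flow line of positive length \cite{OZ2} or of length zero \cite{OZ1}, assuming transversality and immersed joining points. Banyaga and Hurtubise \cite{BH} prove the correspondence in finite dimensional Morse theory.

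For symplectizations, one level cascades in dimension three are glued in the appendix of \cite{CGH}. The closest result to ours is \cite{Yao}, which is applied to embedded contact homology in \cite{Yao2}. Yao expected his theorem to extend to higher dimensions and higher index under transversality assumptions. He left cascades of height greater than one aside, noting that they call for a different choice of weights. To our knowledge the cases of higher height and of non-transverse cascades in symplectizations have not been proved before.

The proofs in \cite{BO,Yao} use exponential weights that peak in the middle of a neck of length $L\sim1/\dt$. A small displacement along the flow line is then enormous in norm. We instead measure the position in the family of orbits in the supremum norm. We measure its velocity, and all the other modes, against the function
\[
\omega(s)=\dt+L^{-1}+e^{-\kappa s}+e^{-\kappa(L-s)} .
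\]
In this norm the nonlinear equation has bounded derivatives of all orders, whatever the value of $\dt L$. We also parametrize each neck by its height in the symplectization, so that its conformal modulus and twist become part of the solution.

Several ingredients are borrowed. The splitting into slow and fast modes is used for decay estimates in \cite[Appendix]{BO} and \cite[Section 9]{Yao}. Treating a neck as a boundary value problem near a slow manifold comes from geometric singular perturbation theory \cite{Fen}, which is applied to a finite dimensional adiabatic limit in \cite{SX}. Gluing by matching boundary values follows the pattern of \cite{KM}. Obstruction sections are in the spirit of \cite{HT}.

\subsection{Outline}

Sections \ref{sec:setup} and \ref{sec:trans} define cascades, convergence and transversality, and state the theorem. Section \ref{sec:geo} rewrites the Cauchy Riemann equation near a Morse-Bott family. Section \ref{sec:lin} inverts its linearization over a neck. Section \ref{sec:neck} solves the equation on a neck and finds the limit of the boundary values. Section \ref{sec:glue} glues, and Section \ref{sec:surj} proves surjectivity of gluing.

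\section{Morse-Bott setup and convergence to cascades}\label{sec:setup}

Let $R$ be the Reeb field, $\phi^t$ its flow, $\xi=\ker\lambda$, and $a$ the $\R$ coordinate on $M$. Compatibility of $J$ means that $J$ is $\R$-invariant, $J\p_a=R$, $J\xi=\xi$, and $d\lambda(\cdot,J\cdot)$ is a metric on $\xi$. We give $M$ the metric $da^2+\lambda^2+d\lambda(\cdot,J\cdot)$. Fix any $f\in C^\infty(Y)$ and any $\lambda_\dt$-compatible $J_\dt$ with
\[
\|J_\dt-J\|_{C^l}\le C_l\,\dt\quad\text{for all }l .
\]

A \emph{Morse-Bott family} of period $T$ is a closed connected submanifold $N\subset Y$, invariant under the flow and fixed pointwise by $\phi^T$, with $T_xN=\ker(d\phi^T_x-1)$. When working with $N$ we put $S^1=\R/T\mathbb Z$ and $\gamma_x(t)=\phi^t(x)$. The action of $S^1$ on $N$ is called rotation. It is locally free, so $N/S^1$ is an orbifold.

Give $N$ the metric obtained by averaging over rotations. Then $TN=\R R\oplus\cH$ orthogonally, where $\cH=TN\cap\xi\cong TN/\R R$. Put
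\[
F(x)=\frac1T\int_0^Tf(\phi^tx)\,dt,\qquad V=\nabla F .
\]
The vector field $V$ is a rotation invariant section of $\cH$, and we write $\phi_F^\tau$ for its flow. We assume that $\op{Hess}F$ is nondegenerate on $\cH_p$ at each critical point $p$.

\begin{definition}\label{def:cascade}
A \textbf{cascade} $\bu$ is a finite connected directed graph, with vertex set $\op{Vert}$, and the following data. An edge $e$ runs from a lower vertex $e^-$ to an upper vertex $e^+$. We allow \textbf{legs}, which are edges with only one of the two vertices.
\begin{enumerate}
\item Each vertex $v$ carries a nonconstant $J$-holomorphic curve $u_v:(\dot\Sigma_v,j_v)\to M$ with smooth connected domain. It has one positive puncture for each outgoing edge and one negative puncture for each incoming edge.
\item Each edge $e$ carries a Morse-Bott family $N_e$. At the corresponding puncture of $u_{e^\pm}$ we are given cylindrical coordinates in which the curve converges exponentially to $(s,\gamma_{x_e^\pm}(t))$, with $x_e^\pm\in N_e$.
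\item Each edge carries a trajectory $y_e$ of $V$ of one of three kinds.
\begin{itemize}
\item A \textbf{finite} edge has a time $\tau_e\in[0,\infty)$ and a trajectory $y:[0,\tau_e]\to N_e$ from $x_e^-$ to $x_e^+$.
\item An \textbf{infinite} edge has $\tau_e=\infty$. It has a trajectory $y^-$ on $[0,\infty)$ starting at $x_e^-$ and a trajectory $y^+$ on $(-\infty,0]$ ending at $x_e^+$. Both converge to the same critical point $p_e$.
\item A leg has only $y^-$ or only $y^+$, converging to a critical point $p_e$.
\end{itemize}
\item For $h\in\R^{\op{Vert}}$ put $\ell_e(h)=h(e^+)-h(e^-)$. There is an $\bar h$ with $\ell_e(\bar h)=\tau_e$ for all finite edges.
\end{enumerate}
A trivial cylinder may be a vertex only if its orbit is not critical and neither of its edges is finite. We write $\op{Im}y_e$ for the closure of the image of $y_e$.
\end{definition}

\begin{remark}\label{rem:levels}
A connected cascade with levels, as in \cite{Bou,SFT,Yao}, gives such a graph if it has no interior nodes. The nontrivial components are vertices, and chains of trivial cylinders and flow segments are merged into edges. Each complete flow line in a broken trajectory is recorded by one trivial cylinder vertex. The function $\bar h$ adds up the finite times between levels. Since the $x_e^\pm$ are points of $N_e$ and not of $N_e/S^1$, the data include the asymptotic matchings.
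\end{remark}

\begin{convention}\label{conv:stab}
We stabilize domains as in \cite[Convention 3.3]{Yao} and \cite{Par}. If $u_v$ is a plane or a nontrivial cylinder, its projection to $Y$ is an immersion somewhere. We add marked points there and require each to map to $\R\times\Delta$, where $\Delta\subset Y$ is a transverse disc of codimension two. On a trivial cylinder we add one marked point, and take $\Delta$ transverse to the plane spanned by $R$ and $V$.

We fix a point $o_v\in\dot\Sigma_v$, translate so that $a(u_v(o_v))=0$, and shift the coordinates at the punctures accordingly. We fix a Teichm\"uller slice $\mathcal J_v$ through $j_v$ for the marked surface, supported in a compact set \cite[Section 3.1]{Wen}. For a large number $b$, let $\Sigma_v$ be the compact surface obtained by removing the \emph{tails} $\{|s|>b\}$.
\end{convention}

Take the surfaces $\Sigma_v$ with complex structures in $\mathcal J_v$. For each edge insert a standard cylinder, called a \emph{neck}, attached by the identity at the bottom and by a rotation at the top. For each leg attach a half cylinder. A \emph{plumbed curve} is a $J_\dt$-holomorphic map $u$ on such a surface that satisfies the marked point conditions. We consider it up to translation. Its \emph{heights} are $a_v=a(u(o_v))$.

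\begin{definition}\label{def:conv}
Let $\dt_\nu\to0$. A sequence of $J_{\dt_\nu}$-holomorphic curves $u_\nu$ \textbf{converges} to $\bu$ if they can be presented as plumbed curves, with heights $a^\nu$, so that the following hold.
\begin{enumerate}
\item[(C1)] For each $v$ the complex structures converge to $j_v$, and $u_\nu-a_v^\nu\to u_v$ in $C^\infty_{loc}(\dot\Sigma_v)$. Here the tails are identified with the adjacent necks.
\item[(C2)] $\dt_\nu\ell_e(a^\nu)\to\tau_e$ for each edge that is not a leg.
\item[(C3)] Each neck has a continuous rotation angle $\vartheta_\nu(s)$ with two properties. Near each boundary circle, on an interval of length tending to infinity, it is the constant that restores the $t$ coordinate of the adjacent vertex. If $s_\nu$ moves infinitely far from the boundary, then a subsequence of $u_\nu(s_\nu+s,t+\vartheta_\nu(s_\nu))$ converges in $C^\infty_{loc}$, after translation, to the trivial cylinder over some $\gamma_x$ with $x\in\op{Im}y_e$.
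\end{enumerate}
\end{definition}

\begin{remark}
This is the usual notion of convergence. Plumbing gives a local universal family for the stable nodal domain. Marked points can be moved onto $\R\times\Delta$ by transversality. At a trivial cylinder vertex this works because the projected curve is $C^0$ close to the surface swept out by the flow line. Condition (C3) says that the necks collapse onto the flow lines and that the matchings converge. In the setting of \cite{Yao}, (C2) and (C3) follow from Sections 9 and 10 there.
\end{remark}

\section{Transversality}\label{sec:trans}

We first separate the variations of heights that deform the cascade from those that serve as gluing parameters. Inside $\R^{\op{Vert}}$ define
\[
H_0=\{h:\ell_e(h)=0\text{ whenever }\tau_e<\infty\}\ \subset\ H_1=\{h:\ell_e(h)=0\text{ whenever }\tau_e=0\}.
\]
Choose a complement $H$ of $H_0$ in $H_1$. Then choose $P$ with
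\[
\R^{\op{Vert}}=H\oplus P\oplus\R\mathbf 1,\qquad H_0\subset P\oplus\R\mathbf 1 .
\]

\begin{definition}
A pair $(\dt,g)\in(0,\ep)\times P$ is \textbf{$\ep$-admissible} if the numbers $\ell_e=\ell_e(\bar h/\dt+g)$ satisfy $\ell_e>1/\ep$, and moreover $|\dt\ell_e-\tau_e|<\ep$ on finite edges and $\dt\ell_e>1/\ep$ on infinite edges.
\end{definition}

If all $\tau_e$ lie in $(0,\infty)$, then $P=0$ and $(\dt,0)$ is admissible for small $\dt$. For any cascade with levels, admissible pairs exist for all small $\dt$. To find one, separate consecutive levels by $T_i/\dt$, $\dt^{-1/2}$ or $\dt^{-2}$, according as the time $T_i$ between them is positive and finite, zero, or infinite. Then apply Step 1 of Section \ref{sec:surj} to these heights.

We write $W^l$ for the Sobolev space $W^{l,2}$. For a section over a cylinder, or a function on an interval, and a positive function $\omega(s)$, we put
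\[
\|\zeta\|_{l,\omega}=\sup_s\ \omega(s)^{-1}\|\zeta\|_{W^l([s,s+1]\times S^1)} .
\]
We write $\zeta=O(\omega)$ if $\|\zeta\|_{2,\omega}\le C$. Note that $W^2$ is an algebra on a unit strip and embeds in $C^0$.

Fix a small $\kappa>0$, below the rates of convergence of the ends of the $u_v$ and below the constant $\kappa_0$ of Lemma \ref{lem:fast}. Consider sections of $u_v^*TM$ which on each tail are an asymptotic vector in $\R\p_a\oplus T_{x_e^\pm}N_e$ plus a section with $\|\cdot\|_{3,\omega}<\infty$, where $\omega=e^{-\kappa|s|}$. Impose the linearized conditions of Convention \ref{conv:stab}, and add the summand $T\mathcal J_v$. On this space let $D_v$ be the linearized Cauchy Riemann operator, with target normed by $\|\cdot\|_{2,\omega}$. It is Fredholm, with the same kernel and cokernel as in the customary weighted Sobolev spaces.

Let $\op{ev}_e^\pm\in\cH_{x_e^\pm}$ be the $\cH$ components of the asymptotic vectors. For an infinite edge or a leg, let $\cH^s\subset\cH_{x_e^-}$ and $\cH^u\subset\cH_{x_e^+}$ be the tangent spaces, modulo $R$, of the stable and unstable manifolds of the orbit through $p_e$.

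\begin{definition}
The \textbf{linearized operator} $\bD$ of $\bu$ acts on the direct sum of the domains of the $D_v$ and the space $H$. Its components are the $D_v$ together with
\begin{align*}
\op{ev}_e^+-d\phi_F^{\tau_e}\op{ev}_e^--\ell_e(h)V&\in\cH_{x_e^+}&&\text{for finite edges},\\
[\op{ev}_e^-]\in\cH/\cH^s,\qquad[\op{ev}_e^+]&\in\cH/\cH^u&&\text{for infinite edges and legs}.
\end{align*}
Put $K=\ker\bD$ and $\cO=\op{coker}\bD$. The cascade is \textbf{transverse} if $\cO=0$. It is \textbf{transverse and rigid} if $K=\cO=P=0$.
\end{definition}

If the $u_v$ are regular, transversality is that of the fiber product defining the cascades. In particular a cascade satisfying \cite[Definition 3.4]{Yao} is transverse and rigid in our sense, once its chains of fixed trivial cylinders are removed. We can now state the correspondence theorem. The orbits $\gamma_p^\dt$ in it are constructed in Proposition \ref{prop:reeb}.

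\begin{theorem}\label{thm:main}
Let $\bu$ be any cascade. There are $\ep_0>0$, a ball $\mathcal B\subset K$ around $0$, and smooth maps $\fs_0,\fs_{\dt,g}:\mathcal B\to\cO$ with the following properties. Here $(\dt,g)$ ranges over the $\ep_0$-admissible pairs, and the dependence on $g$ is smooth.
\begin{enumerate}
\item $\fs_0(0)=0$ and $d\fs_0(0)=0$. The zeros of $\fs_0$ parametrize the cascades near $\bu$ with the same graph and the same edges of time $0$ and of time $\infty$.
\item $\fs_{\dt,g}\to\fs_0$ in $C^\infty(\mathcal B)$ as $\ep\to0$, uniformly over $\ep$-admissible pairs.
\item Each zero $k$ of $\fs_{\dt,g}$ determines a plumbed $J_\dt$-holomorphic curve $u_{\dt,g,k}$. Its legs are asymptotic to the nondegenerate orbits $\gamma^\dt_{p_e}$. Distinct pairs $(g,k)$ give distinct plumbed curves, and these curves converge to $\bu$ as $\ep\to0$ and $k\to0$. If $d\fs_{\dt,g}(k)$ is onto, the curve is Fredholm regular.
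\item If $u_\nu$ converges to $\bu$, then for large $\nu$ it equals $u_{\dt_\nu,g_\nu,k_\nu}$ up to translation. Here $k_\nu\to0$, and $(\dt_\nu,g_\nu)$ is $\ep_\nu$-admissible with $\ep_\nu\to0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] Let $\bu$ be transverse, of any height and index. Then every admissible $(\dt,g)$ and every $k\in\mathcal B$ give a Fredholm regular curve. These curves eventually contain every sequence converging to $\bu$.
\item[(b)] Let $\bu$ be transverse and rigid. Then it glues to a Fredholm regular curve $u_\dt$ for every small $\dt$. Any sequence converging to $\bu$ eventually agrees with $u_{\dt_\nu}$ up to translation.
\item[(c)] Suppose $\dim K=\dim\cO$, and $0$ is an isolated zero of $\fs_0$ of nonzero degree. Then for small $\ep$ every $\ep$-admissible $(\dt,g)$ gives at least one $J_\dt$-holomorphic curve, and these can be chosen to converge to $\bu$.
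\end{enumerate}
\end{corollary}

\begin{proof}
Parts (a) and (b) are the case $\cO=0$. For (c), take any small ball around $0$. By part 2 of the theorem, $\fs_{\dt,g}$ eventually has the same degree as $\fs_0$ on it, so it has a zero there.
\end{proof}

\begin{remark}
The glued curves have Fredholm index $\op{ind}\bD+\dim P+1$. Indeed $D_v$ has index one less than that of $u_v$ with free ends. An edge with two vertices imposes $\op{rk}\cH$ conditions, a positive leg imposes $\op{rk}\cH-\op{ind}_Fp$, and a negative leg imposes $\op{ind}_Fp$. These are exactly the corrections in the index formula \cite[Corollary 5.4]{Bou}, given
\[
\mu_{CZ}(\gamma_p^\dt)=\mu_{RS}(N)-\tfrac12\op{rk}\cH+\op{ind}_Fp .
\]
This last formula \cite[Lemma 2.4]{Bou} depends only on the signs of the small eigenvalues of the asymptotic operator. By \eqref{eq:c} below, these are the signs of $\op{Hess}F$. In case (b) the index is therefore one.
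\end{remark}

\begin{remark}
The injectivity in part 3 concerns plumbed curves. As in any Kuranishi chart, symmetries of $\bu$ can give one curve several presentations, and we do not divide by them. This does not affect the existence and uniqueness statements in Corollary \ref{cor:main}.
\end{remark}

\section{Differential geometry}\label{sec:geo}

In this section we fix a family $N$ and split the Cauchy Riemann equation near it into slow and fast parts.

\subsection{The asymptotic operator}

Let $E_x$ be the space of sections of $\gamma_x^*TM$, with the $L^2$ product normalized by $1/T$. Since $JR=-\p_a$, the equation $\p_su+J\p_tu=0$ can be written as $\p_su-\p_a+J(\p_tu-R)=0$. Its linearization along the trivial cylinder over $\gamma_x$ is therefore $\p_s-A_x$, where
\[
A_x\zeta=-J(\nabla_t\zeta-\nabla_\zeta R).
\]
The linearized Reeb flow preserves $da\wedge\lambda+d\lambda$, so $A_x$ is self-adjoint. Its kernel consists of the periodic solutions of the linearized flow. Hence
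\[
\ker A_x=\R\p_a\oplus\R R\oplus\cH_x ,
\]
and the $L^2$ product restricts to the averaged metric on $T_xN$. The kernel has constant rank and $N$ is compact. So the nonzero eigenvalues have absolute value at least some $\lambda_0>0$.

Let $E_x^\perp$ be the orthogonal complement of the kernel, and let $\pi^\pm$ be the positive and negative spectral projections. For nearby $x,x'$ we identify $E^\perp_{x'}$ with $E_x^\perp$ by pointwise parallel transport followed by projection. We identify $\cH_{x'}$ with $\cH_x$ in the same way. These maps are smooth in $(x,x')$ on every Sobolev space. Along a path, $\nabla_s$ denotes the covariant derivative followed by projection.

By the implicit function theorem in the variables $(a,x)$, a loop close to some $(a,\gamma_x)$ can be written uniquely as $\exp_{(a,\gamma_x)}w$ with $w\in E_x^\perp$ small. This decomposition commutes with rotation of the loop. The number $a$ is the mean height of the loop.

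\subsection{The Cauchy Riemann equation on a neck}

The Reeb field of $\lambda_\dt$ is $R_\dt=e^{-\dt f}(R+\dt X_f)$, where $X_f\in\xi$ satisfies $\iota_{X_f}d\lambda=df$ on $\xi$. Thus $JX_f=\nabla^\xi f$, the $\xi$ component of the gradient. From $J_\dt R_\dt=-\p_a$ we get
\begin{equation}\label{eq:JR}
-J_\dt R=\p_a+\dt\,\Xi+O(\dt^2),\qquad\Xi=f\p_a+\nabla^\xi f .
\end{equation}
The projection of $\Xi|_{\gamma_x}$ to $\ker A_x$ is $F(x)\p_a+V(x)$. Define $w_1(x)\in E_x^\perp$ by
\[
A_xw_1=F\p_a+V-\Xi .
\]

We let the complex structure of the cylinder vary, through two real functions $\beta(s)$ and $\rho(s)>0$:
\begin{equation}\label{eq:CR}
\p_su+(\beta+\rho J_\dt(u))\,\p_tu=0 .
\end{equation}
This is the standard equation in the coordinates $s'=\int_0^s\rho$ and $t'=t-\int_0^s\beta$. Given a function $m(s)$ close to $1$, we substitute
\begin{equation}\label{eq:subst}
u=\exp_{(a(s),\gamma_{x(s)}(t))}\big(\dt w_1(x)+w\big),\qquad\dot a=m+\dot\alpha,\qquad\rho=m(1-\dt F(x))+r,
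\end{equation}
with $w(s)\in E^\perp_{x(s)}$. We collect the small quantities in
\[
z=(\dt,\dot x,\beta,r,w,\nabla_sw,\nabla_tw).
\]

\begin{proposition}\label{prop:system}
Equation \eqref{eq:CR} is equivalent to the system
\begin{subequations}\label{eq:sys}
\begin{align}
\dot\alpha-r&=Q_1,\label{eq:a}\\
\lambda(\dot x)+\beta&=Q_2,\label{eq:b}\\
\dot x^{\cH}-m\dt V(x)&=Q_3,\label{eq:c}\\
\nabla_sw-mA_xw&=Q_4 .\label{eq:d}
\end{align}
\end{subequations}
Each $Q_i$ is a sum of terms bilinear in $z$, with coefficients depending smoothly on $(x,m,z)$. On a unit strip these are smooth maps into $W^2$. Their derivatives of each order are bounded independently of the strip and of $\dt$.
\end{proposition}

\begin{proof}
Pull back the left side of \eqref{eq:CR} by $d\exp$ to get an element of $E_{x(s)}$. The metric is a product and $J_\dt$ is $\R$-invariant. So the result does not depend on $a$, and $\dot\alpha$ enters only through the term $\dot\alpha\p_a$. The remaining terms vanish when $z=0$. By \eqref{eq:JR}, their linear part in $z$ is
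\[
\dot x+\beta R-r\p_a+\nabla_sw-mA_x(w+\dt w_1)+m\dt F\p_a-m\dt\,\Xi .
\]
By the definition of $w_1$ this equals
\[
\dot x+\beta R-r\p_a-m\dt V+\nabla_sw-mA_xw .
\]
Now project to $\R\p_a$, $\R R$, $\cH_x$ and $E_x^\perp$, and apply Taylor's formula to the remainder. The bounds hold because $N$ is compact, $(J_\dt-J)/\dt$ is bounded in $C^\infty$, and $W^2$ is an algebra. The projection to $\ker A_x$ is integration in $t$ against smooth sections, so it preserves $W^2$.
\end{proof}

\subsection{Reeb dynamics}

\begin{proposition}\label{prop:reeb}
Let $p$ be a critical point of $F$. There is a $C^1$ neighborhood of $\gamma_p$ which, for all small $\dt>0$, contains exactly one closed Reeb orbit $\gamma_p^\dt$ of $\lambda_\dt$, parametrized at constant speed, up to rotation. This orbit is nondegenerate and converges to $\gamma_p$.
\end{proposition}

\begin{proof}
Such orbits are the solutions of \eqref{eq:sys} with $m=1$, $\alpha=0$, and $x,w,\beta,r$ independent of $s$. Indeed \eqref{eq:CR} then says that $\p_tu$ is a constant combination of $\p_a$ and $R_\dt$, and periodicity forces $\beta=0$.

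Fix the rotation by taking $x\in\exp_p\cH_p$. The implicit function theorem solves \eqref{eq:a}, \eqref{eq:b} and \eqref{eq:d} for $(r,\beta,w)$. The solution is $O(\dt^2)$ in $C^1$ as a function of $x$. Equation \eqref{eq:c} then reads $V(x)=O(\dt)$, again in $C^1$. It has a unique solution near $p$, and its linearization there is injective. So the linearized Reeb flow has no periodic solution other than multiples of $R_\dt$.
\end{proof}

\section{Linearization over a neck}\label{sec:lin}

We now invert the linear parts of \eqref{eq:d} and \eqref{eq:c}, with bounds independent of the length of the neck. When $L=\infty$, everything referring to the end $s=L$ is omitted. Half cylinders $(-\infty,0]\times S^1$ are treated symmetrically.

\subsection{The fast modes}

\begin{lemma}\label{lem:fast}
There are $\kappa_0,\eta_0,C>0$ with the following property. Let $1/\eta_0\le L\le\infty$. Let $x:[0,L]\to N$ and $m$ satisfy $\|\dot x\|_{C^2},\|m-1\|_{C^2}\le\eta_0$. Let $|\omega'|\le\kappa_0\omega$, with $1\le\omega\le3$ at the endpoints. Then
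\[
w\longmapsto\big(\nabla_sw-mA_xw,\ \pi^-w(0),\ \pi^+w(L)\big)
\]
is an isomorphism whose inverse has norm at most $C$. The domain has the norm $\|\cdot\|_{3,\omega}$. The target has the norm $\|\cdot\|_{2,\omega}$ on the first factor and $W^{5/2}(S^1)$ on the others.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $x$ be constant and $m=1$, and work on a line or half line. Expand in eigenfunctions of $A_x$. Integrate forwards for negative eigenvalues and backwards for positive ones. This gives the usual isomorphism from $W^3$ to $W^2$ and the boundary data. It remains an isomorphism after conjugation by $e^{\pm\lambda_0s/2}$.

So data supported in one unit strip give a solution whose $W^3$ norm on a strip at distance $l$ is at most $Ce^{-\lambda_0l/2}$ times the norm of the data. Summing over strips gives a bounded inverse in our norms, if $\kappa_0=\lambda_0/4$. It is two-sided, because a nonzero homogeneous solution with zero boundary data grows at rate at least $\lambda_0$.

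\textbf{Step 2.} Cover $[0,L]$, with bounded multiplicity, by intervals of length comparable to a large number $\Lambda$. Take a subordinate partition of unity $\chi_i$, and cutoffs $\tilde\chi_i$ equal to $1$ on the support of $\chi_i$. All their derivatives can be made $O(1/\Lambda)$. On each interval the operator is within $C\Lambda\eta_0$ of a constant operator as in Step 1. On the first and last intervals we freeze the coefficients at the endpoint.

Let $G_i$ be the inverses of these constant operators. Then $\sum\tilde\chi_iG_i\chi_i$ is a right inverse up to an error of norm $C(\Lambda^{-1}+\Lambda\eta_0)$. Applying Step 1 to each $\chi_iw$ gives the a priori estimate, with the same error. The norms are suprema, so $C$ does not depend on the number of intervals. Choose $\Lambda$ large and then $\eta_0$ small.
\end{proof}

\subsection{The slow modes}

\begin{convention}
Fix an edge $e$ and drop it from the notation. In this section and the next, $o(1)$ refers to the limit $\dt\to0$, $L\to\infty$, $\dt L\to\tau$. For a leg, $L=\infty$. Constants are independent of $\dt$ and $L$.
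\end{convention}

Put
\[
\sigma=\dt+L^{-1},\qquad\omega=\sigma+e^{-\kappa s}+e^{-\kappa(L-s)},\qquad s_*=\kappa^{-1}\log(1/\sigma).
\]
Then $s_*\to\infty$, $\sigma s_*\to0$ and $s_*/L\to0$. We also have
\begin{equation}\label{eq:omega}
\omega\le3e^{-\kappa s}\ \text{ on }[0,s_*],\qquad\omega\le3\sigma\ \text{ on }[s_*,L-s_*].
\end{equation}

We choose a reference path $\bar x:[0,L]\to N$ from $x^-$ to $x^+$. For a finite edge, $\bar x(s)=y(\tau s/L)$. For a leg, $\bar x(s)=y^-(\dt s)$. For an infinite edge, we use $y^-(\dt s)$ on the first half and $y^+(\dt(s-L))$ on the second. We interpolate between them in a chart at $p$, using a fixed cutoff function of $\dt(s-L/2)$. In all cases, including $\tau=0$,
\begin{equation}\label{eq:ref}
\dot{\bar x}=O(\sigma),\qquad\dot{\bar x}-\dt V(\bar x)=o(\sigma),
\end{equation}
and the same holds for the higher derivatives.

For a section $q$ of $\bar x^*\cH$ we define its \emph{slow datum} $S(q)$. On a finite edge it is $q(s_*)$. On an infinite edge it is $(\pi^sq(s_*),\pi^uq(L-s_*))$, and on a leg it is $\pi^sq(s_*)$. Here the vectors are transported along $\bar x$ to the nearer endpoint, and $\pi^s,\pi^u$ are the orthogonal projections to $\cH^s,\cH^u$.

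\begin{lemma}\label{lem:slow}
The operator $q\mapsto(\nabla_sq-\dt\op{Hess}F(\bar x)q,\ S(q))$ is an isomorphism with uniformly bounded inverse. The domain has the norm $\|q\|_\infty+\|\nabla_sq\|_{2,\omega}$, and the first factor of the target has the norm $\|\cdot\|_{2,\omega}$.
\end{lemma}

\begin{proof}
Since $\dt\le\omega$, it is enough to bound $\|q\|_\infty$; the equation then bounds $\nabla_sq$. On a finite edge, $\dt L$ and $\int_0^L\omega$ are bounded, and Gronwall's inequality applies.

In the other cases $\sigma\le2\dt$, and we use the standard argument from Morse theory \cite{Sch}. Suppose there is a sequence with $\|q\|_\infty=1$ whose images tend to zero. In the variable $\dt s$, the right hand side of the equation is the sum of a term tending to zero uniformly and a term tending to zero in $L^1$.

Recenter at points where $|q|\ge1/2$ and pass to a limit. Since $\dt s_*\to0$, we get a nonzero bounded solution of the linearized gradient flow, of one of three kinds. It lies along $y^-$ and has $\pi^sq(0)=0$, or it lies along $y^+$ and has $\pi^uq(0)=0$, or it lies along the constant trajectory at $p$ on all of $\R$. A bounded solution along $y^-$ has $q(0)\in\cH^s$, and one along $y^+$ has $q(0)\in\cH^u$. The Hessian at $p$ is nondegenerate. So all three are impossible.

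For $L<\infty$, $S$ imposes $\op{rk}\cH$ conditions, so injectivity implies surjectivity. On a leg, the linearized flow has an exponential dichotomy, so each bounded right hand side has a bounded solution. The bounded homogeneous solutions form a space of dimension $\dim\cH^s$. On that space $S$ is injective, hence onto.
\end{proof}

\section{Solving the equation on a neck}\label{sec:neck}

\subsection{Setup}

Fix a cutoff $\chi$ supported in $[0,1)$ and equal to $1$ near $0$. Fix a bump function $\psi$ supported in $(1/3,2/3)$ with integral $1$. Given $\mu\in\R$ and $c^\pm\in\R^2$, we look for solutions of \eqref{eq:sys} of the form
\begin{equation}\label{eq:gauge}
\begin{gathered}
m=1+\mu\psi(s/L),\qquad(\alpha,\theta)=c^-\chi(s)+c^+\chi(L-s),\\
a=\alpha+\int_0^sm,\qquad x=\phi^{\theta}\exp_{\bar x}q,\quad q\in\cH_{\bar x}.
\end{gathered}
\end{equation}
On a leg $m=1$. The parameter $\mu$ changes the height of the neck by $\mu L$, and so changes the flow time by $\mu\dt L$.

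We say that such a solution is \emph{in gauge}. A holomorphic cylinder whose loops follow $\gamma_{\bar x}$ closely can be put in gauge in only one way, once $L$ and $\mu$ are given. Its boundary loops determine $c^\pm$, its mean height determines the variable $s$, and the condition on $x$ determines the rotation of each loop.

The unknown is $U=(q,w,\beta,r)$, where $w$ is transported to $E^\perp_{\bar x}$. Its norm is
\[
\|U\|=\|q\|_\infty+\|\nabla_sq\|_{2,\omega}+\|w\|_{3,\omega}+\|\beta\|_{2,\omega}+\|r\|_{2,\omega}.
\]
The \emph{data} of a solution are $d=(c^\pm,w^\pm,\bar q)$, where
\[
w^-=\pi^-w(0),\qquad w^+=\pi^+w(L),\qquad\bar q=S(q).
\]
They lie in a Hilbert space that does not depend on $\dt$ or $L$. Let $\Theta(U)$ consist of the differences of the two sides of \eqref{eq:sys}, transported to $\bar x$ and measured in $\|\cdot\|_{2,\omega}$, together with $(w^\pm,\bar q)$.

We also need the \emph{tail problem}. Here $\dt=0$, $L=\infty$, $\bar x\equiv x^-$, and the slow datum is $q(\infty)$. The weight is $e^{-\kappa s}$ or $e^{-\kappa s/2}$. Its solutions are $J$-holomorphic half cylinders converging to orbits in $N$. There is a symmetric tail problem at $x^+$.

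\subsection{Solution of the neck equation}

\begin{proposition}\label{prop:neck}
There are $\eta_1,\eta_2>0$ such that the following holds sufficiently close to the limit. For $|\mu|+|d|<\eta_2$ there is a unique solution with data $d$ and $\|U\|<\eta_1$. It satisfies $\|U\|\le C(|\mu|+|d|)+o(1)$, and its derivatives of each order in $(\mu,d)$ are uniformly bounded. On the ball of radius $\eta_1$, the derivative of $\Theta$ in $U$ is invertible and
\begin{equation}\label{eq:stab}
\|U-U'\|\le C\|\Theta(U)-\Theta(U')\| .
\end{equation}
The same statements hold for the tail problems.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We bound the derivatives of $\Theta$ on a small fixed ball. By \eqref{eq:gauge}, $\dot x$ is a linear combination of $\dot{\bar x}$, $\nabla_sq$ and $\dot\theta$, with coefficients smooth in $(\bar x,q,\theta)$. Each of these three is $O(\omega)$. So is $\dot\alpha$. Hence $z$ and all of its derivatives in $(U,\mu,c^\pm)$ are $O(\omega)$.

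Every term of \eqref{eq:sys} contains a factor from $z$, or is $\dot\alpha$. By Proposition \ref{prop:system}, the other factors and their derivatives are bounded in $W^2$ on each unit strip. The Leibniz rule now shows that all derivatives of $\Theta$ in $(U,\mu,c^\pm)$ are uniformly bounded.

\textbf{Step 2.} At $U=0$, $\mu=0$, $c^\pm=0$, we have $z=O(\sigma)$. There $Q_i=O(\sigma^2)$, and the derivative of $Q_i$ has operator norm $O(\sigma)$. With \eqref{eq:ref} this gives $\|\Theta(0)\|=o(1)$.

The quotient $N\to N/S^1$ is a Riemannian submersion, and the left side of \eqref{eq:c} is the gradient flow equation in a uniformizing chart. So up to an operator of norm $o(1)$, the derivative of \eqref{eq:sys} in $U$ is
\[
(q,w,\beta,r)\longmapsto\big(-r,\ \ \beta+\mathcal Cq,\ \ \nabla_sq-\dt\op{Hess}F\,q,\ \ \nabla_sw-A_{\bar x}w\big),
\]
with $\mathcal C$ uniformly bounded. This operator is triangular. With the boundary data included, it is uniformly invertible by Lemmas \ref{lem:fast} and \ref{lem:slow}. For a tail the third component is $\p_sq$, which is plainly invertible with the datum $q(\infty)$.

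\textbf{Step 3.} Steps 1 and 2 are the hypotheses of the inverse function theorem, with uniform constants. That theorem gives all the claims.
\end{proof}

\subsection{The limit of the boundary values}

Let $B^\pm(\mu,d)$ be the two boundary loops of the solution, of class $W^{5/2}$. We translate the upper one down by $(1+\mu)L$. Let $B_\infty^\pm(c^\pm,w^\pm,q_\infty)$ be the boundary loops for the tail problems. By uniqueness, the two choices of weight give the same $B^\pm_\infty$.

Define $q^\pm(\mu,\bar q)\in\cH_{x^\pm}$ as follows. On a finite edge, $q^-=\bar q$, and $\exp_{x^+}q^+$ is a small rotation of $\phi_F^{(1+\mu)\tau}(\exp_{x^-}\bar q)$. On an infinite edge or a leg, $\exp_{x^-}q^-$ is the point of the local stable manifold along $y^-$ for which $\pi^sq^-$ is the given component of $\bar q$. We define $q^+$ in the same way with the unstable manifold. These maps are smooth, by the stable manifold theorem. Put
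\[
B_0^\pm(\mu,d)=B_\infty^\pm\big(c^\pm,w^\pm,q^\pm(\mu,\bar q)\big).
\]

\begin{proposition}\label{prop:limit}
After decreasing $\eta_2$, we have $B^\pm\to B_0^\pm$ uniformly with all derivatives on the ball $|\mu|+|d|<\eta_2$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We compare the solution $U$ with a tail near $s=0$. Transport $U|_{[0,s_*]}$ to $x^-$. Multiply $(q-q(s_*),w,\beta,r)$ by a cutoff that drops from $1$ to $0$ on $[s_*-1,s_*]$. This gives a configuration $\tilde U$ for the tail problem, with data $(c^-,w^-,q(s_*))$. By \eqref{eq:omega} its norm is at most $C\|U\|$ for the weight $e^{-\kappa s/2}$.

On $[0,s_*]$ we have $m=1$. The neck and tail equations differ there because of $\dt$ and $\dot{\bar x}$, which are $O(\sigma)$, and because the base point has moved by $O(\sigma s)$. The total difference is $O(\sigma+\sigma s\,\omega)=O(\sigma)$. The cutoff contributes $O(\omega(s_*))=O(\sigma)$. Beyond $s_*$, the configuration $\tilde U$ is an exact solution.

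For the weight $e^{-\kappa s/2}$ the error therefore has norm at most $C\sigma e^{\kappa s_*/2}=C\sigma^{1/2}$. By \eqref{eq:stab}, $\tilde U$ is within $C\sigma^{1/2}$ of the tail with the same data. Thus
\[
B^-=B_\infty^-(c^-,w^-,q(s_*))+O(\sigma^{1/2}),
\]
and similarly for $B^+$ with $q(L-s_*)$.

\textbf{Step 2.} We show that $q(s_*)\to q^-$ and $q(L-s_*)\to q^+$, uniformly in the data. By \eqref{eq:c} and \eqref{eq:omega},
\begin{equation}\label{eq:flow}
\dot x^{\cH}=m\dt V(x)+O(\sigma^2)\quad\text{on }[s_*,L-s_*].
\end{equation}
On a finite edge, $\sigma^2L\to0$, and the integral of $m\dt$ over this interval tends to $(1+\mu)\tau$. Gronwall's inequality in $N/S^1$ gives the claim.

On an infinite edge or a leg, take any sequence of data, and pass to a subsequence along which $\bar q$ converges. In the variable $\dt s$, a further subsequence of the paths $x$ converges, modulo rotation, to a trajectory of $V$. This trajectory stays in a small tube around $y^-$ for all positive time, and it has the limiting value of $\pi^sq(0)$. By the stable manifold theorem it starts at $\exp_{x^-}q^-$. The upper end is symmetric.

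The same argument shows that
\begin{equation}\label{eq:qsmall}
\sup_{[s_*,L-s_*]}|q|\to0\quad\text{if }(\mu,\bar q)\to0 .
\end{equation}
Indeed, at points where $\dt s$ and $\dt(L-s)$ both diverge, the recentered limit is a complete trajectory near the critical orbit, and so is constant.

\textbf{Step 3.} Steps 1 and 2 show that $G=B^\pm-B_0^\pm$ tends to zero uniformly, in a fixed chart on the space of loops. Its derivatives are uniformly bounded by Proposition \ref{prop:neck}. At points at distance more than $t$ from the boundary of the ball, Taylor's formula gives
\[
\|dG\|\le2t^{-1}\sup\|G\|+t\sup\|d^2G\| .
\]
Applying this repeatedly shows that all derivatives tend to zero on a smaller ball.
\end{proof}

\section{Gluing cascades}\label{sec:glue}

In this section we prove parts 1 to 3 of Theorem \ref{thm:main}.

\subsection{Setup}

Choose $b$ so large that the tails of the $u_v$ are within a small number $\eta'\ll\eta_2$ of trivial cylinders, in $C^6$ with the weight $e^{-\kappa(|s|-b)}$. Put in gauge, they solve the tail problems, with $q(\infty)=0$. This determines data $d_e^0$ of size $O(\eta')$ with $\bar q=0$.

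Our unknowns are the following:
\begin{itemize}
\item maps $u_v':\Sigma_v\to M$ of class $W^3$ near $u_v$, satisfying the conditions of Convention \ref{conv:stab}, and complex structures $j_v'\in\mathcal J_v$;
\item a vector $h\in H$ near $0$;
\item data $d_e$ near $d_e^0$ for each edge.
\end{itemize}
They form a ball in a fixed Hilbert space, whose center is given by $\bu$. For an admissible pair $(\dt,g)$ put
\begin{equation}\label{eq:heights}
a=\frac{\bar h+h}{\dt}+g,\qquad L_e=\ell_e(\bar h/\dt+g)-2b,\qquad\mu_e=\frac{\ell_e(h)}{\dt L_e}.
\end{equation}
We place $u_v'$ at height $a_v$. The neck with parameters $(L_e,\mu_e,d_e)$ then has exactly the height needed to run from $a_{e^-}+b$ to $a_{e^+}-b$. Define
\[
\bT_{\dt,g}=\Big(\bar\p_{j_v',J_\dt}u_v',\quad u'_{e^\pm}|_{\text{circle of }e}-B_e^\pm(\mu_e,d_e)\Big).
\]
The boundary loops of the $u_v'$ are translated by $\pm b$, and differences of loops are taken in a fixed chart. The target is a fixed sum of spaces $W^2(\Sigma_v)$ and $W^{5/2}(S^1)$.

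As $\ep\to0$, the linear function $\mu_e$ tends to $\ell_e(h)/\tau_e$ if $0<\tau_e<\infty$, and to zero otherwise. Define $\bT_0$ using these limits, $J$, and $B_0^\pm$. Proposition \ref{prop:limit} gives
\begin{equation}\label{eq:Tconv}
\bT_{\dt,g}\to\bT_0\quad\text{uniformly with all derivatives.}
\end{equation}

For fixed $\dt$, the map $\bT_{\dt,g}$ is smooth in $g$. To see this, identify nearby intervals $[0,L]$ by a smooth family of diffeomorphisms respecting the points $s_*$ and $L-s_*$. The neck equation then depends smoothly on $L$, and the implicit function theorem applies.

\subsection{Linear theory}

\begin{lemma}\label{lem:D}
The derivative of $\bT_0$ at the center is Fredholm, with kernel $K$ and cokernel $\cO$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Cut each $\dot\Sigma_v$ along $\p\Sigma_v$. Let $\bD'$ act on sections $\zeta$ that are $W^3$ on each piece. It records $\bD$ on each piece and the jump of $\zeta$ across each circle. The domain and target of $\bD$ are subspaces of those of $\bD'$.

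The quotient of the domains is measured by the jumps of $\zeta$, $\p_s\zeta$ and $\p_s^2\zeta$. The quotient of the targets is measured by the recorded jump, and by the jumps of the right hand side and its $s$ derivative. For each circle, both quotients are $W^{5/2}\oplus W^{3/2}\oplus W^{1/2}$. The operator has the form $\p_s+(\text{terms without }s\text{ derivatives})$ there, so the induced map is triangular with invertible diagonal. By the snake lemma, $\bD'$ and $\bD$ have the same kernel and cokernel.

\textbf{Step 2.} Consider a variation of $(U,c^\pm)$ on a tail $u$. Let $\zeta$, $\beta_1$ and $r_1$ be the resulting variations of $u$, $\beta$ and $r$. In holomorphic coordinates the variation of the map is
\[
\zeta-\Big(\int_0^sr_1\Big)\p_{s'}u+\Big(\int_0^s\beta_1\Big)\p_{t'}u .
\]
The vectors $\p_{s'}u$ and $\p_{t'}u$ are close to $\p_a$ and $R$. So the linearization of \eqref{eq:gauge} determines the two integrals from this section, pointwise in $s$.

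We thus have an isomorphism between variations of $(U,c^\pm)$ and the sections used by $\bD'$ on the tail. It intertwines the linearized equations and preserves boundary values. It takes the variation of $q(\infty)$ to $\op{ev}_e^\pm$.

\textbf{Step 3.} Consider the components of $\bD'$ given by the equations on the tails and the conditions on the edges. By Step 2 and Proposition \ref{prop:neck} they are onto, since $\op{ev}_e^\pm$ can be prescribed freely.

The conditions on the edges say that $\op{ev}_e^\pm$ is the derivative of $q^\pm(\mu_e,\bar q)$ along some variation of $\bar q$. So the kernel of these components is parametrized by the variations of $(u_v',j_v',h,d_e)$. On this kernel the remaining components of $\bD'$ are $d\bT_0$. Restricting to the kernel of a surjective component changes neither kernel nor cokernel.
\end{proof}

\subsection{Construction of the curves}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts 1 to 3]
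\textbf{Step 1.} Split the unknowns as $K\oplus K'$, and the target as $\op{im}d\bT_0\oplus\cO$. By Lemma \ref{lem:D} and \eqref{eq:Tconv}, the implicit function theorem applies on a fixed neighborhood of the center. It solves the first component of $\bT_{\dt,g}=0$ uniquely for the $K'$ variable, as a function of $k\in\mathcal B$. Let $\fs_{\dt,g}(k)$ be the remaining component, and define $\fs_0$ from $\bT_0$ in the same way. Part 2 follows from \eqref{eq:Tconv}. By construction $\fs_0(0)=0$ and $d\fs_0(0)=0$.

\textbf{Step 2.} At a zero of $\bT_{\dt,g}$, pass to holomorphic coordinates on each neck and attach it to the maps $u_v'$. The result is a continuous, piecewise $C^1$ map that is holomorphic away from finitely many circles. It is a weak solution, so it is smooth. This is the plumbed curve $u_{\dt,g,k}$.

Its heights determine $(h,g)$, and uniqueness of the gauge determines the $d_e$. So the plumbed curve determines $(g,k)$.

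In the same way, a zero of $\bT_0$ gives $J$-holomorphic curves whose ends are joined by trajectories, of times $\tau_e+\ell_e(h)$ on the finite edges. Conversely, take a cascade of the same type that is close to $\bu$ in the weighted norms. By the uniqueness in Proposition \ref{prop:neck}, it gives a zero of $\bT_0$. This proves part 1.

\textbf{Step 3.} On a leg the gradient is bounded, so the energy is finite by Stokes' theorem. Any sequence of shifts to infinity therefore subconverges to a trivial cylinder over an orbit of $\lambda_\dt$. This orbit is within $C\eta_2$ of $\gamma_{p_e}$. We may take $\eta_2$ small enough for Proposition \ref{prop:reeb} to apply, so the orbit is $\gamma^\dt_{p_e}$. A finite energy half cylinder with a nondegenerate limit orbit converges to it exponentially \cite{HWZ,Bou}.

\textbf{Step 4.} Let $\ep\to0$ and $k\to0$. The unknowns then converge to the center. This gives (C2). With Step 1 of Proposition \ref{prop:limit} and elliptic regularity, it also gives (C1).

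Away from the boundary of a neck we have $z\to0$, because $z=O(\omega)$. We also have $q\to0$ there, by \eqref{eq:qsmall} and $\nabla_sq=O(\omega)$. This gives (C3), with the angle that relates the gauge to the holomorphic coordinates. On the tails of the $u_v$ that angle tends to zero at infinity, so a small change makes it constant near the boundary.

\textbf{Step 5.} Suppose $d\fs_{\dt,g}(k)$ is onto. Then $d\bT_{\dt,g}$ is onto at the corresponding zero, and the linearized neck problems are invertible. So we can solve the linearized equation on the whole curve for any smooth compactly supported right hand side. The solution is a continuous, piecewise $W^3$ section together with a variation of complex structure. On the necks the latter is given by the variations of $\beta$ and $\rho$.

On a leg, the section and these variations are bounded. We remove the variations far out on the leg by a reparametrization, as in Step 2 of Lemma \ref{lem:D}. The section then solves the homogeneous equation there and grows at most linearly. The limit orbit is nondegenerate, so the section converges exponentially to a combination of $\p_a$ and $R_\dt$.

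Modulo reparametrization, the remaining variation of complex structure lies in a Teichm\"uller slice \cite[Section 3]{Wen}. So the image of the usual linearized operator of $u_{\dt,g,k}$ contains all smooth compactly supported forms. The image is closed, so the operator is onto.
\end{proof}

\section{Surjectivity of gluing}\label{sec:surj}

It remains to show that a sequence converging to $\bu$ enters the ball on which our solutions are unique.

\begin{proof}[Proof of Theorem \ref{thm:main}, part 4]
Take $\nu$ large, and drop it from the notation where possible. By (C1), (C3) and the choice of $b$, every unit strip of every neck is within $C\eta'$ in $C^6$ of a trivial cylinder over an orbit in $N_e$. In particular the mean height increases along the neck at a rate close to $1$, and $\ell_e(a^\nu)\to\infty$. The constants below do not depend on $b$, so we may assume $C\eta'\ll\eta_0,\eta_1,\eta_2$.

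\textbf{Step 1: the parameters.} After a translation, write $a^\nu=(\bar h+h)/\dt+g$ with $h\in H$ and $g\in P$. By (C2), $\ell_e(\dt a^\nu-\bar h)\to0$ on all finite edges. So $\dt a^\nu-\bar h$ is within $o(1)$ of $H_0\subset P\oplus\R\mathbf 1$, and therefore $h\to0$.

Since $\ell_e(h)=0$ whenever $\tau_e=0$, it follows that $(\dt,g)$ is $\ep_\nu$-admissible with $\ep_\nu\to0$. Define $L_e$ and $\mu_e$ by \eqref{eq:heights}. Then $\mu_e\to0$. We now work on one neck.

\textbf{Step 2: decay.} Decompose the loops as in \eqref{eq:subst}. The heights of the boundary loops determine the first components of $c^\pm$, which are $O(\eta')$. Reparametrize $s$ so that the mean height is given by \eqref{eq:gauge}. We do not yet rotate the loops.

We then have a solution of \eqref{eq:sys} on $[0,L]$ with $\beta=0$ and $\|z\|_{C^3}\le C\eta'$. Put
\[
\mathcal N=\|w\|_{3,\omega}+\|r\|_{2,\omega}+\|\dot x-m\dt V(x)\|_{2,\omega}.
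\]
This is finite because $\omega\ge\sigma>0$. We have $\|z\|_{2,\omega}\le C(1+\mathcal N)$. Since the $Q_i$ are quadratic, $\|Q_i\|_{2,\omega}\le C\eta'(1+\mathcal N)$.

Apply Lemma \ref{lem:fast} along the path $x$ to \eqref{eq:d}, and use the other three equations directly. This gives
\[
\mathcal N\le C\eta'+C\eta'(1+\mathcal N).
\]
Hence
\begin{equation}\label{eq:apriori}
\mathcal N\le C\eta',\qquad\dot x=m\dt V(x)+O(\omega^2).
\end{equation}

\textbf{Step 3: the slow motion.} Let $s_\nu$ move infinitely far from the boundary. We claim that
\[
\op{dist}\big(\phi^{\vartheta_\nu(s_\nu)}x(s_\nu),\ \bar x(s_\nu)\big)\to0 .
\]
The set $\op{Im}y_e$ is compact. It meets each Reeb orbit at most once, because $F$ is strictly monotone along it. By (C3) it is therefore enough to prove the claim modulo rotation.

If $s_\nu\le s_*$, the claim follows from (C1) and $\dot x=O(\omega)$, since $\int_l^{s_*}\omega\le Ce^{-\kappa l}+o(1)$ for each fixed $l$. The same holds at the upper end. On $[s_*,L-s_*]$, \eqref{eq:apriori} gives \eqref{eq:flow}. So Gronwall's inequality proves the claim when $\dt s_\nu$ or $\dt(L-s_\nu)$ is bounded.

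Suppose both diverge. Recentered at $s_\nu$, the paths subconverge in the variable $\dt s$ to a complete trajectory of $V$. By (C3) it lies in $\op{Im}y_e$ modulo rotation. A nonconstant complete trajectory would leave this set through an endpoint. So the limit is constant and lies on the orbit of $p_e$. Since $\bar x(s_\nu)\to p_e$ as well, the claim follows.

\textbf{Step 4: the gauge.} By Step 3 and (C1), the continuous path $\phi^{\vartheta_\nu}x$ is within $C\eta'$ of $\bar x$ everywhere. The map $(\theta,q)\mapsto\phi^\theta\exp_{\bar x}q$ is a chart of uniform size. So the boundary loops determine the second components of $c^\pm$. Moreover a small correction of $\vartheta_\nu$, vanishing at the boundary, gives a smooth angle $\vartheta$ with
\[
\phi^\vartheta x=\phi^\theta\exp_{\bar x}q,\qquad\|q\|_\infty+|c^\pm|\le C\eta' .
\]

Differentiate this identity. Up to a relative error $O(\eta')$, the vector $\nabla_sq-\dot\vartheta R$ is the sum of four terms:
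\[
\dot x-m\dt V(x),\qquad m\dt V(x)-\dot{\bar x},\qquad-\dot\theta R,\qquad O(\eta')\,\dot{\bar x},
\]
where all vectors are transported to $\bar x$. By \eqref{eq:apriori} and \eqref{eq:ref}, each has norm at most $C\eta'$ in $\|\cdot\|_{2,\omega}$. Since $\nabla_sq$ is orthogonal to $R$, we get
\[
\|\nabla_sq\|_{2,\omega}+\|\dot\vartheta\|_{2,\omega}\le C\eta' .
\]

The map $u_\nu(s,t+\vartheta(s))$ is in gauge. It solves \eqref{eq:CR} with $\beta=-\dot\vartheta$. The rotation changes $\|w\|_{3,\omega}$ by a bounded factor. So $\|U\|\le C\eta'<\eta_1$, and the data have size at most $C\eta'<\eta_2$. By Proposition \ref{prop:neck}, the neck is the solution constructed there.

\textbf{Step 5: conclusion.} By (C1), the maps on $\Sigma_v$, the complex structures, and the data $c^\pm,w^\pm$ converge to those of $\bu$. By Step 3, $\bar q\to0$, and by Step 1, $h\to0$. So $u_\nu$ gives a zero of $\bT_{\dt_\nu,g_\nu}$ that converges to the center of the ball. By the uniqueness in Step 1 of the proof of parts 1 to 3, this zero comes from a zero $k_\nu$ of $\fs_{\dt_\nu,g_\nu}$, and $k_\nu\to0$.
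\end{proof}

\end{document}
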